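\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rank}{rank}

\title{Polynomial time reconstruction of depth three and depth four circuits with bounded top fan-in over every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give randomized polynomial time algorithms for the black-box reconstruction of sums of boundedly many products of low degree polynomials. They work in the worst case, over a finite field $\F$ of any size and characteristic. Let $k,\delta$ be constants and let $f$ be an $n$-variate polynomial computed by a circuit of degree $d$.
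\begin{itemize}
\item $[$Any rank$]$: If the circuit has depth four, top fan-in $k$ and bottom fan-in $\delta$, we find an algebraic branching program for $f$ in time $(nd\log|\F|)^{O(1)}$. Depth three is the case $\delta=1$. The top fan-in may even be unbounded, provided the product gates have transcendence degree at most $k$.
\item $[$High rank$]$: If the circuit has depth three and top fan-in $k$, and every two gates are at rank distance at least $7k^4\lceil\log 2d\rceil$, we recover the circuit itself in time $(nd\log|\F|)^{O(1)}$.
\end{itemize}
This proves a conjecture of Sinha \cite{Sin22}, who obtained polynomial time for depth three circuits with $k=2$ and rank $\Omega(\log^3d)$. For general constant $k$, the best earlier algorithms for depth three take quasi-polynomial time, and need either a small field \cite{KS09} or large characteristic \cite{SSV25}.
\end{abstract}

\section{Introduction}

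In the reconstruction problem we may evaluate an unknown polynomial at points of our choice. We are promised that it has a small arithmetic circuit from a given class, and we must produce a small circuit for it. An algorithm is \emph{proper} if its output belongs to the promised class.

Depth three circuits with top fan-in $k$ compute sums of $k$ products of linear forms, and they have long been a test case for this problem. Write $n$ for the number of variables and $d$ for the degree. Shpilka \cite{Shp09} reconstructed these circuits for $k=2$. Karnin and Shpilka \cite{KS09} did so for every constant $k$ (see \cite{PSV24} for a correction). Both algorithms take time quasi-polynomial in $d$ and $|\F|$. For $k=2$, Sinha gave an algorithm in characteristic zero \cite{Sin16}, and then one over finite fields with polynomial dependence on $\log|\F|$ \cite{Sin22}. The latter is proper and takes polynomial time at rank $\Omega(\log^3d)$. At lower ranks, down to $5$, it is improper and takes quasi-polynomial time.

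Sinha conjectured that every constant $k$ admits an efficient algorithm, with polynomial dependence on $\log|\F|$, which is proper at least at high rank. Since then Saraf and Shringi \cite{SS25} have treated $k=3$ over $\mathbb R$ and $\mathbb C$. Saraf, Shringi and Varadarajan \cite{SSV25} have treated every constant $k$ over $\mathbb R$, $\mathbb C$ and finite fields of large characteristic. These algorithms take quasi-polynomial time and output generalized depth three circuits. Polynomial time is known for multilinear circuits \cite{BSV21,PSV24} and for non-degenerate ones \cite{KS19}. At depth four, worst case algorithms are known for multilinear circuits \cite{GKL12,BSV20} and for sums of powers \cite{KST26}. This leaves two questions.

{\bf (Q1)} Is Sinha's conjecture true, with fully polynomial running time and in every characteristic? {\bf (Q2)} Is polynomial time still possible when linear forms are replaced by polynomials of bounded degree? We answer both affirmatively.

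\subsection{Our Results}

\paragraph{Notation and Preliminaries:} Throughout, $\F$ is a finite field of characteristic $p$, $x=(x_1,\dots,x_n)$, $d\ge2$ and $L=\lceil\log_2 2d\rceil$. A $\Sigma\Pi\Sigma\Pi^{\delta}$ circuit is a sum of \emph{gates}, each a product of polynomials of degree at most $\delta$. Its \emph{algebraic rank} is the transcendence degree of the gates, and so is at most the top fan-in. A $\Sigma\Pi\Sigma(k,n,d,\F)$ circuit is a sum of $k$ products of $d$ linear forms over $\F$. The \emph{distance} $\Delta(T,T')$ between two such products is the dimension of the span of the linear factors of $TT'/\gcd(T,T')^2$. This is the rank of the circuit $T+T'$ in the sense of \cite{Sin22}.

\begin{theorem}[Any rank reconstruction]\label{thm:any}
Fix $k$ and $\delta$. There is a randomized algorithm which, given $n,d$ and black-box access to $f\in\F[x]$ computed by a $\Sigma\Pi\Sigma\Pi^\delta$ circuit of degree at most $d$ and algebraic rank at most $k$, runs in time $(nd\log|\F|)^{O(1)}$ and with probability $1-o(1)$ outputs an algebraic branching program over $\F$ computing $f$. For $\delta=1$ the exponent of the running time is $k^{O(1)}$.
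\end{theorem}

\begin{theorem}[High rank reconstruction]\label{thm:high}
Fix $k$. Let $f=T_1+\dots+T_k$ be a $\Sigma\Pi\Sigma(k,n,d,\F)$ circuit with $\Delta(T_a,T_b)\ge 7k^4L$ for all $a\neq b$. There is a randomized algorithm which, given $n,d$ and black-box access to $f$, runs in time $(nd\log|\F|)^{O(1)}$ and with probability $1-o(1)$ outputs $T_1,\dots,T_k$, in some order, as products of linear forms over $\F$.
\end{theorem}

As in \cite{Sin22}, when $\F$ is small the queries may come from an extension of size $(nd)^{O(1)}$. We add a few remarks.
\begin{itemize}
\item The two theorems together answer {\bf (Q1)}, where for $k>2$ we read ``high rank'' as large pairwise distance. Theorem \ref{thm:any} answers {\bf (Q2)}. We know of no published worst case polynomial time algorithm for depth three with $k=3$, or for depth four with $k=\delta=2$.
\item Theorem \ref{thm:any} covers every expression $H(T_1,\dots,T_k)$ of formal degree at most $d$, where $H$ is an arbitrary polynomial and the $T_i$ are gates. For $\delta=1$ this model was studied in identity testing \cite{ASSS16}. At depth three the theorem also gives quasi-polynomial time for polylogarithmic $k$.
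\item In fixed characteristic, distance of order $\log d$ is needed for $f$ to determine its gates. Let $P(x_1)=\prod_v(x_1+v)$, where $v$ runs over the $\F_p$-span of $a$ other variables, so that $d=p^a$. Since $P$ is additive (compare the identities in \cite{KS07}), we have $P(x_1)+P(x_2)=P(x_1+x_3)+P(x_2-x_3)$. The two gates on each side are at distance $\log_pd+2$.
\item Theorem \ref{thm:any} is improper. Its output has polynomial size but, unlike those of \cite{KS09,Sin22,SSV25}, does not have bounded depth. Proper reconstruction at every rank remains open. For $\delta\geq 2$ the exponent is very large and we do not estimate it.
\end{itemize}

The proofs rest on two propositions. For the first, fix an $n\times r$ matrix $V$ and new variables $t_0$ and $t=(t_1,\dots,t_r)$. Let $\K=\Fb(x)$, and for a form $g$ put
\[
\hat g=g(t_0x+Vt)\in\K[t_0,t].
\]
A random $V$ is \emph{faithful} (Definition \ref{def:faithful}) as soon as $r$ exceeds the algebraic rank.

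\begin{proposition}[Separation]\label{prop:sep}
Let $f$ be computed by a homogeneous $\Sigma\Pi\Sigma\Pi^\delta$ circuit of degree $d$ to which $V$ is faithful. Let $h\in\K[t_0,t]$ be a nonzero multiple of $t_0$. Then there are $N<\binom{r+\delta+1}{\delta}$ factors $g_1,\dots,g_N$ of the circuit, and integers $\omega_1,\dots,\omega_N$ of absolute value at most $N!\,d^N$, such that the $\K$-span of
\[
\Big\{\hat g_1^{\alpha_1}\cdots\hat g_N^{\alpha_N}\ :\ \sum_j\alpha_j\deg g_j=d,\quad \sum_j\alpha_j\omega_j\ge0\Big\}
\]
contains $\hat f$ and does not contain $h$.
\end{proposition}

The second proposition solves equations whose unknowns are polynomials. In its simplest case we are given black boxes $\Phi(x,z)$ and $\Psi(x,z)$ with $z=(z_1,\dots,z_c)$. We seek $G=(G_1,\dots,G_c)$ of degree at most $\delta$ with $\Phi(x,G(x))=0$ and $\Psi(x,G(x))\ne0$. A general \emph{system} (Definition \ref{def:system}) may also have several equations and some unknown scalars, called parameters.

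\begin{proposition}[Solving for unknown polynomials]\label{prop:solve}
Fix $b,c,\delta$, and let $\E$ be $\F$ or $\Fb$. There are a constant $C=C(b,c,\delta)$ and a randomized algorithm with the following property. Its input is black-box access to a system over $\F$ of degree at most $D\ge2$, with $s\ge 1$ equations, $b$ parameters, and $c$ unknown polynomials of degree at most $\delta$. It runs in time $(nsD\log|\F|)^C$. Except with probability $(nsD)^C/|\F|$, it outputs a solution over $\E$ if one exists, and $\#$ otherwise. If $\delta=1$ and $\E=\Fb$, then $C$ is polynomial in $b+c$.
\end{proposition}

\subsection{Ideas and analysis of main algorithms}

\subsubsection{Theorem \ref{thm:any}: Key ideas for Algorithm \ref{alg:any}}
The form $\hat f$ has only $d^{O(1)}$ coefficients, and one of them is $f(x)$. Those not involving $t_0$ are constants, which we can interpolate. We determine the others by collecting explicit linear equations over $\F(x)$ that $\hat f$ satisfies.

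As long as the equations do not determine $\hat f$, they have a nonzero solution $h$ divisible by $t_0$. By Proposition \ref{prop:sep}, some equation holds for $\hat f$, fails for $h$, and is described by boundedly many polynomials of degree at most $\delta$. Proposition \ref{prop:solve} finds an equation with these properties. After $d^{O(1)}$ rounds, Cramer's rule gives $f$.

\paragraph{Comparison with \cite{Sin22,SS25,SSV25}:} These works study the subspaces on which $f$ vanishes and extract linear forms of the circuit from them. Our equations generalize such vanishing conditions, but they need not come from the circuit, since any valid new equation makes progress. For this reason Theorem \ref{thm:any} needs no uniqueness statement and no Sylvester--Gallai theorem. Learning $f$ through a linear equation that it satisfies is also the approach of \cite{KST26} to sums of powers, where the equation is a differential equation.

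\subsubsection{Theorem \ref{thm:high}: Key ideas for Algorithm \ref{alg:high}}
Divide $f$ by the largest possible power of a linear form, restrict to the zero set of that form, and repeat fewer than $k$ times. For a suitable sequence of forms, which we call a flag, only one gate survives, so the result is a product of linear forms. We show that the converse holds for every flag avoiding one fixed space of dimension $O(\log d)$. Proposition \ref{prop:solve} supplies $O(\log d)$ independent flags for which the result is a product. A constant fraction of them isolate the same gate, and we can afford to try all subsets. The gate is then recovered from its projections by linear algebra.

\paragraph{Comparison with \cite{Shp09,KS09}:} The plan of isolating a gate and gluing its projections is due to these papers. They find the required restrictions by exhaustive search, at quasi-polynomial cost. We find them one at a time by solving equations, and we tolerate wrong ones.

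\subsubsection{Proposition \ref{prop:sep}: Key ideas}
Faithfulness implies that $h$ is not integral over the ring generated by the gates. Hence some valuation is nonnegative on all gates and negative on $h$. The factors $\hat g$ lie in a $\K$-space of bounded dimension, so boundedly many of them capture the valuation on all the others. Faithful maps come from \cite{BMS13}. The valuation plays the role that local rings play in the identity test of Kayal and Saxena \cite{KS07}.

\subsubsection{Proposition \ref{prop:solve}: Key ideas}
We expand an equation around a random point $a$ and treat $G(a)$ as a tuple of new parameters. After a Hasse derivative and a $p$-power root, the expansion has a nonzero linear term in the unknowns. This expresses the top homogeneous part of one unknown through the remaining parts, and we recurse.

Shifting and then eliminating a top degree part is the mechanism of Draisma's noetherianity theorem \cite{Dra19} and of the shift theorem for $\mathbf{GL}$-varieties \cite{BDES23,BDS24}. Here we make it run in polynomial time on black-box equations of unbounded degree. For a fixed prime field, a fixed function $\Gamma$ and $f$ of bounded degree, decompositions $f=\Gamma(G_1,\dots,G_c)$ were found in \cite{BHT15} by higher order Fourier analysis.

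\section{Preliminaries}

\subsection{Notations and definitions}
A \emph{form} is a homogeneous polynomial. It \emph{splits} if it is a nonzero scalar times a product of linear forms over the algebraic closure. For a space $U$ of linear forms, $\V(U)$ is their common zero set. Subspaces are \emph{independent} if their sum is direct. The Hasse derivative $\partial_z^{(\alpha)}\Phi$ is the coefficient of $w^\alpha$ in $\Phi(z+w)$. Random elements are uniform in $\F$, and $\#$ denotes failure.

\begin{definition}[$\Sigma\Pi\Sigma\Pi^\delta$ circuit]
This is an expression $T_1+\dots+T_m$ in which each gate $T_i$ is a nonzero scalar times a product of nonconstant polynomials in $\Fb[x]$ of degree at most $\delta$. These polynomials are the \emph{factors} of the circuit. Its degree is $\max_i\deg T_i$. It is \emph{homogeneous} if all factors are forms and all gates have the same degree.
\end{definition}

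\begin{definition}[Faithful matrix]\label{def:faithful}
An $n\times r$ matrix $V$ is \emph{faithful} to the circuit if the substitution $x\mapsto Vt$ is injective on $\Fb[T_1,\dots,T_m]$.
\end{definition}

\begin{definition}[System]\label{def:system}
A \emph{system} has parameters $\theta=(\theta_1,\dots,\theta_b)$ and unknowns $z=(z_1,\dots,z_c)$ with degree bounds $e_1,\dots,e_c\in[\delta]$. It consists of \emph{equations} $\Phi_1,\dots,\Phi_s$ and an \emph{inequation} $\Psi(\theta,x,z)$. Each $\Phi_j$ is a polynomial in $\theta$ and in three copies $(x^l,z^l)$, $l\in[3]$, of $(x,z)$, called \emph{slots}. The degree of the system is the largest total degree of these polynomials. A \emph{solution over $\E$} is a pair $\theta^*\in\E^b$, $G\in\E[x]^c$ with $\deg G_i\le e_i$ such that, as polynomials,
\[
\Phi_j\big(\theta^*,x^1,G(x^1),x^2,G(x^2),x^3,G(x^3)\big)=0\quad(j\in[s]),\qquad \Psi(\theta^*,x,G(x))\ne0.
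\]
\end{definition}

\begin{definition}[Multiplicities and projections]
A \emph{point} is a nonzero linear form up to scaling. For a product $T$ of linear forms, $\mu_T(\ell)$ is the multiplicity of the point $\ell$ in $T$. For a finitely supported $\Q$-valued function $\mu$ on points, $\rank\mu$ is the dimension of the span of its support. Thus $\Delta(T,T')=\rank(\mu_T-\mu_{T'})$. The \emph{projection} of $\mu$ along a space $U$ of linear forms is the function on points modulo $U$ given by
\[
\pi_U\mu(\ell)=\sum_{u\in U}\mu(\ell+u)\qquad(\ell\notin U).
\]
\end{definition}

\begin{definition}[Flags and initial forms]
A \emph{flag} of length $j$ is a sequence $u=(u_1,\dots,u_j)$ of independent linear forms over $\F$. Let $U$ be its span and complete $u$ to coordinates $(u,y)$. For $0\ne g=\sum_\alpha g_\alpha(y)u^\alpha$, let $\ord_u(g)$ be the lexicographically least $\alpha$ with $g_\alpha\ne0$. Let $\ini_u(g)$ be this $g_\alpha$, viewed as a polynomial on $\V(U)$. Neither depends on the choice of $y$.
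\end{definition}

The map $\ord_u$ is additive and $\ini_u$ is multiplicative. Let $T$ be a product of linear forms. Then the $i$-th entry of $\ord_u(T)$ counts the factors of $T$ in $sp\{u_1,\dots,u_i\}\setminus sp\{u_1,\dots,u_{i-1}\}$, and $\ini_u(T)$ is a product of linear forms with multiplicity function $\pi_U\mu_T$.

\subsection{Known results}
We freely use dense interpolation in a bounded number of variables. We also use the Schwartz--Zippel lemma: a nonzero polynomial of degree $D$ over any extension of $\F$ vanishes at a random point with probability at most $D/|\F|$.

\begin{lemma}[Solving polynomial equations]\label{lem:eqs}
Given $s$ polynomials over $\F$ of degree at most $D$ in $b$ variables, a randomized algorithm with error probability at most $1/|\F|$ finds
\begin{enumerate}
\item a common zero in an explicit finite extension of $\F$, if there is one over $\Fb$, in time $(sD\log|\F|)^{b^{O(1)}}$ \cite{Chi86,Ier89};
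\item for fixed $b$, a common zero in $\F^b$, if there is one, in time $(sD\log|\F|)^{O(1)}$ \cite{HW99}.\footnote{The paper \cite{HW99} is phrased for prime fields, and the method is the same for all finite fields. Small fields are searched exhaustively. Otherwise one computes the absolutely irreducible components. On a component defined over $\F$, random linear sections find a rational point, by the Lang--Weil bound. Any other component is replaced by its intersection with its Frobenius image, which has smaller dimension.}
\end{enumerate}
\end{lemma}

\begin{lemma}[Black-box factorization, \cite{KT90}]\label{lem:factor}
In randomized time $(nd\log|\F|)^{O(1)}$ one can decide whether a black-box form of degree at most $d$ is a product of linear forms over $\F$, and if so find them.
\end{lemma}

\begin{lemma}[Bertini's theorem, \cite{Jou83}]\label{lem:bertini}
In every characteristic, the restriction of an absolutely irreducible form in at least three variables to a generic three dimensional subspace is absolutely irreducible.
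\end{lemma}

\begin{lemma}[Rank bound, \cite{SS13}]\label{lem:rank}
Over any field, suppose that $\kappa$ nonzero products of $e\le d$ linear forms sum to zero and that no nonempty proper subsum vanishes. After division by their gcd, their linear factors span a space of dimension less than $3\kappa^2L$. In particular, any two of the products are at distance less than $3\kappa^2L$.
\end{lemma}

\begin{lemma}[Algebraic independence, \cite{BMS13}]\label{lem:bms}
Let $T_1,\dots,T_m\in\Fb[x]$ have degree at most $d$ and transcendence degree $\kappa$.
\begin{enumerate}
\item If $\kappa<m$, they satisfy a nonzero polynomial relation of degree at most $d^\kappa$.
\item Some substitution of affine forms in $\kappa$ variables for $x$ preserves their transcendence degree.
\item Any substitution that preserves their transcendence degree is injective on $\Fb[T_1,\dots,T_m]$.
\end{enumerate}
\end{lemma}

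\begin{lemma}[Corollary 5.22 in \cite{AM69}]\label{lem:val}
If an element $h$ of a field is not integral over a subring $A$, then the field has a valuation $\nu$, with values in an ordered abelian group, such that $\nu\ge0$ on $A$ and $\nu(h)<0$.
\end{lemma}

\begin{lemma}[Operations on branching programs, \cite{Ber84,Str73}]\label{lem:abp}
From algebraic branching programs (ABPs) one can construct in polynomial time an ABP for a sum, a product or a determinant of the polynomials they compute. The same holds for an exact quotient, given a point at which the denominator is nonzero.
\end{lemma}

An ABP over a finite extension $\F'$ also yields ABPs over $\F$ for the components of its output in a basis of $\F'/\F$: replace every scalar by its multiplication matrix.

In the proofs of both theorems we assume that $|\F|$ exceeds a sufficiently large fixed power of $nd$. The polynomially many random choices are then all successful with probability $1-o(1)$. For a smaller field we work in an extension. The ABP of Theorem \ref{thm:any} descends as just described. The linear factors found in Theorem \ref{thm:high} lie over the original field once their first nonzero coefficients are scaled to $1$.

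\section{Any Rank Reconstruction: Proof of Theorem \ref{thm:any}}

We first homogenize, replacing $f$ by $x_0^df(x/x_0)$. Its black box is simulated by interpolation on lines through the origin. It has a homogeneous $\Sigma\Pi\Sigma\Pi^\delta$ circuit of degree $d$ with gates $x_0^dT_i(x/x_0)$, whose transcendence degree is at most $k+1$. Setting $x_0=1$ recovers $f$. We keep the names $f,T_i,x,n$ for the homogenized objects, and put $r=k+2$.

Let $S$ be the $\K$-space of forms of degree $d$ in $(t_0,t)$, and let $S_0\subset S$ consist of the multiples of $t_0$. Write $M=\dim S\le(d+1)^r$ and $M_0=\dim S_0$. Elements of $S$, and linear functionals on $S$, are written in the monomial basis. The coefficients of $\hat f$ can be evaluated at any point by interpolation in $(t_0,t)$.

A \emph{pattern} consists of an integer $1\le N<\binom{r+\delta+1}{\delta}$, degrees $d_1,\dots,d_N\in[\delta]$, integers $\omega_1,\dots,\omega_N$ with $|\omega_j|\le N!\,d^N$, and an integer $0\le\rho<M$. Given a pattern, take forms $\gamma_1,\dots,\gamma_N$ in $(t_0,t)$ of degrees $d_1,\dots,d_N$, whose coefficients are distinct new variables $z$. Let $A(z)$ be the matrix whose columns are the products $\prod_j\gamma_j^{\alpha_j}$ with $\sum\alpha_jd_j=d$ and $\sum\alpha_j\omega_j\ge0$. For scalar matrices $R$ with $\rho+1$ rows and $R'$ with $\rho$ columns, define the linear functional
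\begin{equation}\label{eq:lambda}
\lambda_z(v)=\det\big(R\cdot[\,A(z)R'\mid v\,]\big),\qquad v\in S.
\end{equation}

\begin{algorithm}[H]
\caption{Any rank reconstruction}\label{alg:any}
\textbf{Input -} Black-box access to $f$, integers $n,d$.\\
\textbf{Output -} An ABP or $\#$.
\begin{enumerate}
\item Pick a random $V\in\F^{n\times r}$ and interpolate $f(Vt)$. Set $\Lambda\gets\emptyset$.
\item While $|\Lambda|<M_0$:
\begin{enumerate}
\item Compute ABPs over $\F$ for the coefficients of a nonzero $h\in S_0$ killed by every functional in $\Lambda$.
\item For each pattern, pick random $R,R'$. Apply Proposition \ref{prop:solve}, with $\E=\Fb$ and all degree bounds equal to $\delta$, to the equation $\Phi=\lambda_z(\hat f)$ and the inequation $\Psi=\lambda_z(h)$. Stop at the first solution $G$. If there is none, {\bf Return} $\#$.
\item Let $G$ be defined over the extension $\F'$. Expand $\lambda_{G(x)}$ in a basis of $\F'/\F$. Add to $\Lambda$ one component that does not kill $h$.
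\end{enumerate}
\item Solve the equations $\lambda(v)=-\lambda(f(Vt))$, $\lambda\in\Lambda$, for $v\in S_0$ by Cramer's rule. {\bf Return} an ABP for the coefficient of $t_0^d$ in $v$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:faithful}
The matrix $V$ is faithful except with probability $d^{O(r^2)}/|\F|$.
\end{lemma}
\begin{proof}
Let $T_1,\dots,T_\kappa$ be a transcendence basis among the gates, so that $\kappa<r$. By Part 2 of Lemma \ref{lem:bms}, they remain algebraically independent on some affine subspace of dimension $\kappa$. That subspace lies in the image of some $V\in\Fb^{n\times r}$. For this $V$, the polynomials $\prod_{i\le\kappa}T_i(Vt)^{\alpha_i}$ with $|\alpha|\le d^\kappa$ are linearly independent. So some maximal minor of their coefficient matrix is a nonzero polynomial in the entries of $V$, and its degree is $d^{O(r^2)}$. Wherever this minor is nonzero, $V$ is faithful by Parts 1 and 3.
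\end{proof}

\begin{lemma}\label{lem:progress}
If $V$ is faithful, then with high probability some system in Step 2(b) has a solution.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:sep} to $h$. Let $G$ list the coefficients of $\hat g_1,\dots,\hat g_N$. These are polynomials in $x$ of degree at most $\delta$. Take the pattern with $d_j=\deg g_j$, the weights $\omega_j$, and $\rho=\rank_\K A(G)$.

The column space of $A(G)$ contains $\hat f$. Hence $[A(G)R'\mid\hat f]$ has rank at most $\rho$, and $\lambda_G(\hat f)=0$ for all $R,R'$. The column space does not contain $h$. Hence $\lambda_G(h)\neq0$ when $R'$ and $R$ select suitable columns and rows. So $\lambda_G(h)$ is a nonzero polynomial over $\K$ of degree at most $2\rho+1$ in the entries of $R,R'$. It remains nonzero at a random choice, except with probability $2M/|\F|$.
\end{proof}

We now prove correctness. We claim that the members of $\Lambda$ always have coefficients in $\F[x]$, kill $\hat f$, and have linearly independent restrictions to $S_0$.

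Suppose this holds at the start of a round. In Step 2(a), evaluation at a random point locates a nonsingular $|\Lambda|\times|\Lambda|$ submatrix of the matrix of $\Lambda$ on $S_0$. Adjoining one more column and taking signed maximal minors gives $h$. (If $\Lambda$ is empty, take $h=t_0^d$.) By Lemma \ref{lem:progress}, Step 2(b) finds some $G$ with $\lambda_G(\hat f)=0$ and $\lambda_G(h)\ne0$. Both $\hat f$ and $h$ have coefficients in $\F[x]$. So every component of $\lambda_G$ kills $\hat f$, and some component, which random evaluation identifies, does not kill $h$. Since $\Lambda$ kills $h$, this component is independent of $\Lambda$ on $S_0$. This proves the claim.

The system in Step 3 is therefore square and nonsingular. The form $v=\hat f-f(Vt)$ lies in $S_0$ and satisfies it. The coefficient of $t_0^d$ in this form is $f(x)$.

\begin{lemma}
Algorithm \ref{alg:any} takes time $(nd\log|\F|)^{O(1)}$. For $\delta=1$ the exponent is $k^{O(1)}$.
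\end{lemma}
\begin{proof}
There are $M_0$ rounds, and at most $M\cdot(\delta Nd)^{O(N^2)}$ patterns for each $N$. Each system has no parameters and $c\le N\binom{r+\delta}{\delta}$ unknowns.

By \eqref{eq:lambda}, the coefficients of $\lambda_z$ have degree at most $Md$ in $z$. So in every round the members of $\Lambda$ have degree at most $\delta Md$ in $x$, and $h$ has degree at most $\delta M^2d$ in $x$. All the systems therefore have degree at most $2\delta M^2d$. Proposition \ref{prop:solve} then bounds the time of each call, and with it $[\F':\F]$, by a polynomial that does not depend on the round.

The ABPs of a new functional are built from \eqref{eq:lambda} and the explicit polynomials $G$ alone, so their sizes do not accumulate. Lemma \ref{lem:abp} gives ABPs of polynomial size for $h$ and for the output.

For $\delta=1$ we have $N\le r+1$ and $c\le(r+1)^2$. All the exponents above, including that of Proposition \ref{prop:solve}, are then $k^{O(1)}$.
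\end{proof}

\section{High Rank Reconstruction: Proof of Theorem \ref{thm:high}}

For $k=1$ the theorem is Lemma \ref{lem:factor}, so let $k\ge2$. By Lemma \ref{lem:rank}, $f\ne0$.

The gates are determined by $f$. Indeed, suppose that $f=T_1'+\dots+T_k'$ is another $\Sigma\Pi\Sigma(k,n,d,\F)$ circuit, and partition $\sum T_i-\sum T_i'$ into minimal vanishing subsums. Since $3(2k)^2L\le7k^4L$, no part contains two of the $T_i$. Each part has at least two terms. By counting, each $T_i$ is paired with exactly one $T'_j$ and equals it.

The algorithm uses three lemmas, which are proved in the subsections below.

\begin{lemma}[Isolation]\label{lem:isolate}
There is a space $B$ of linear forms with $\dim B\le k^3L$ for which the following hold.
\begin{enumerate}
\item If $u$ is a flag of length less than $k$ with $sp(u)\cap B=0$, and $\ini_u(f)$ splits, then $\ini_u(f)=\ini_u(T_i)$ for some $i$.
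\item For every space $B_0$ of linear forms with $\dim B_0\le2(k-1)k^3L$, there is a flag $u$ of length in $[k-1]$ such that $sp(u)\cap B_0=0$ and $\ini_u(f)$ splits.
\end{enumerate}
\end{lemma}

\begin{lemma}[Flag search]\label{lem:search}
Given $B_0$ and black-box access to any form $f$ of degree $d$, one can find a flag $u$ as in Part 2 of Lemma \ref{lem:isolate}, if one exists, together with a black box for $\ini_u(f)$. This takes randomized time $(nd\log|\F|)^{O(1)}$.
\end{lemma}

\begin{lemma}[Gluing]\label{lem:glue}
Let $U_1,\dots,U_{4L}$ be independent nonzero spaces of linear forms, and let $T$ be a product of $d$ linear forms. Then $\mu_T$ can be computed in polynomial time from the $U_j$ and the projections $\pi_{U_j}\mu_T$.
\end{lemma}

\begin{algorithm}[H]
\caption{High rank reconstruction}\label{alg:high}
\textbf{Input -} Black-box access to $f$, integers $n,d,k$.\\
\textbf{Output -} A $\Sigma\Pi\Sigma(k,n,d,\F)$ circuit or $\#$.
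\begin{enumerate}
\item If $k=1$, {\bf Return} the factorization of $f$ into linear forms, or $\#$ if there is none.
\item Set $B_0\gets0$. Repeat $2k^3L$ times: find a flag $u$ by Lemma \ref{lem:search}, apply Lemma \ref{lem:factor} to $\ini_u(f)$, and set $B_0\gets B_0+sp(u)$. If a search fails, {\bf Return} $\#$.
\item For every set of $4L$ of these flags whose initial forms factored into linear forms:
\begin{enumerate}
\item Run the procedure of Lemma \ref{lem:glue} on the multiplicity functions of the initial forms. Skip this set unless the result is the multiplicity function of a product $T$ of $d$ linear forms.
\item Scale $T$ so that $\ini_u(T)=\ini_u(f)$ for one chosen flag $u$ in the set. Skip this set if that is impossible.
\item Run the algorithm on $f-T$ with $k-1$. If it returns $C$ and $f-T-C$ passes a randomized identity test, {\bf Return} $T+C$.
\end{enumerate}
\item {\bf Return} $\#$.
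\end{enumerate}
\end{algorithm}

We first check correctness. By Part 2 of Lemma \ref{lem:isolate}, Step 2 produces $2k^3L$ flags, and their spans are independent. At most $\dim B\le k^3L$ of these spans meet $B$ nontrivially. By Part 1, each of the other flags, of which there are at least $k^3L\ge4kL$, satisfies $\ini_u(f)=\ini_u(T_i)$ for some $i$. So some $4L$ flags share the same $i$, and for this set Steps 3(a) and 3(b) give $T=T_i$. The circuit $f-T_i$ satisfies the hypothesis of the theorem for $k-1$, so the recursive call succeeds. Every returned circuit has passed an identity test. With high probability it computes $f$, and then its gates are $T_1,\dots,T_k$.

For the running time, Step 3 tries at most $2^{2k^3L}\le(4d)^{2k^3}$ sets, and the recursion has depth $k$. All subroutines take polynomial time on every input, including those arising from wrong choices of $T$. The total is $(nd\log|\F|)^{O(1)}$.

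\subsection{Isolating a gate: Proof of Lemma \ref{lem:isolate}}
The next lemma is a form of the hypercube argument behind the use of locally decodable codes in \cite{DS07,Shp09} and behind Lemma 6.2 of \cite{Sin22}.

\begin{lemma}\label{lem:cube}
Let $\mu\neq0$ be a finitely supported $\Q$-valued function on an affine space. Let $U_1,\dots,U_j$ be independent nonzero spaces of directions, and suppose that $\mu$ sums to zero on every coset of every $U_i$. Then the support of $\mu$ has at least $2^j$ elements.
\end{lemma}
\begin{proof}
The case $j=0$ is clear. For $j\geq1$, some coset of $U_j$ contains two points of the support. They lie in different cosets of $U_1+\dots+U_{j-1}$. Apply induction to the restriction of $\mu$ to each of these two cosets.
\end{proof}

For $a\ne b$ put $\mu_{ab}=\mu_{T_a}-\mu_{T_b}$. Call a space $U$ of dimension at most $k$ \emph{bad for $\{a,b\}$} if $\rank\pi_U\mu_{ab}<3k^4L$. The zero space is not bad.

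\begin{lemma}\label{lem:bad}
An independent family of spaces that are bad for $\{a,b\}$ has at most $2L$ members.
\end{lemma}
\begin{proof}
Suppose that $U_1,\dots,U_{2L+1}$ is such a family, with sum $U$. Then $\dim U\le3kL\le k^4L$. So we can choose $6k^4L$ forms in the support of $\mu_{ab}$ that are independent modulo $U$.

Let $W_j\supseteq U_j$ be the preimage of the span of the support of $\pi_{U_j}\mu_{ab}$. Since $\dim (W_j+U)/U<3k^4L$, the space $W_j+U$ contains fewer than half of the chosen forms. By averaging, some chosen form $\ell$ lies outside $W_j+U$ for at least $L+1$ indices $j$.

Distinct elements of the affine space $\ell+U$ are distinct points, and $\mu_{ab}(\ell)\ne0$. For each of these $L+1$ indices, $\ell+U$ is disjoint from $W_j$. Hence $\mu_{ab}$ sums to zero on every coset of $U_j$ in $\ell+U$. By Lemma \ref{lem:cube} the support of $\mu_{ab}$ has at least $2^{L+1}>2d$ points, which is impossible.
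\end{proof}

For each pair choose a maximal independent family of bad spaces, and let $B$ be the sum of all the chosen spaces. Then $\dim B\le\binom k2\cdot2L\cdot k\le k^3L$. By maximality,
\begin{equation}\label{eq:good}
\dim U\le k\ \text{ and }\ U\cap B=0\quad\Longrightarrow\quad\rank\pi_U\mu_{ab}\ge3k^4L\ \text{ for all }a\ne b.
\end{equation}
For a flag $u$, let $I(u)$ be the set of $i\in[k]$ for which $\ord_u(T_i)$ is least. If the sum $\sum_{i\in I(u)}\ini_u(T_i)$ is nonzero, then it equals $\ini_u(f)$.

\paragraph{Proof of Part 1:} It suffices to show that if $|I(u)|\ge2$, then this sum is neither zero nor split. Suppose otherwise. We obtain a vanishing sum over $\Fb$ consisting of the products $\ini_u(T_i)$, $i\in I(u)$, and at most one further product, all of the same degree. Partition it into minimal vanishing subsums. Some part contains two of the $\ini_u(T_i)$: either some part avoids the further product, or there is only one part. By Lemma \ref{lem:rank} these two are at distance less than $3(k+1)^2L\le3k^4L$. This contradicts \eqref{eq:good}.

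\paragraph{Proof of Part 2:} Start with the empty flag. We extend it while keeping its span $U$ independent of $B+B_0$, a space of dimension less than $2k^4L$. Suppose that $I(u)$ contains $a\ne b$. By \eqref{eq:good} there is a form $\ell\notin U+B+B_0$ with $\pi_U\mu_{ab}(\ell)\ne0$. Append $\ell$ to $u$. The old entries of each $\ord_u(T_i)$ are unchanged, and the new entries for $T_a$ and $T_b$ differ by $\pi_U\mu_{ab}(\ell)$. So $I(u)$ becomes strictly smaller. After at least one and at most $k-1$ steps we have $I(u)=\{i\}$, and $\ini_u(f)=\ini_u(T_i)$ splits. \qed

\subsection{Finding a flag: Proof of Lemma \ref{lem:search}}
We need equations that detect splitting in every characteristic.

\begin{lemma}\label{lem:split}
For $e\ge1$ there are $e^{O(1)}$ integer polynomials of degree $e^{O(1)}$ in the coefficients of a ternary form $g(\xi_1,\xi_2,\xi_3)$ of degree $e$, which can be evaluated in polynomial time and have the following property. Over any field, if $g_0=g(0,0,1)\ne0$, then they all vanish if and only if $g$ splits.
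\end{lemma}
\begin{proof}
Let $Q=\mathrm{Res}_\tau\big(g(\xi_1,0,\tau),\,g(0,\xi_2,\xi_3-\tau)\big)$. If $g_0\neq0$, write $g(\xi_1,0,\xi_3)=g_0\prod_i(\xi_3+a_i\xi_1)$ and $g(0,\xi_2,\xi_3)=g_0\prod_j(\xi_3+b_j\xi_2)$ over the algebraic closure. Then
\[
Q=g_0^{2e}\prod_{i,j}(\xi_3+a_i\xi_1+b_j\xi_2).
\]
If $g$ divides $Q$, then $g$ splits. If $g$ splits, then $g=g_0\prod_i(\xi_3+a_i\xi_1+b_i\xi_2)$ after reordering the $b_j$, so $g$ divides $Q$. We take the coefficients of the remainder of $g_0^{e^2}Q$ on division by $g$ with respect to $\xi_3$. Pseudo-division computes them as polynomials in the coefficients of $g$.
\end{proof}

We try every length $j\in[k-1]$. Pick random $v_1,\dots,v_j\in\V(B_0)$, and skip this $j$ if they are dependent. Choose coordinates $(y',y)\in\F^j\times\F^{n-j}$ in which they span $\{y=0\}$. A fixed flag of length $j$ with $sp(u)\cap B_0=0$ is independent on $\V(B_0)$. It is therefore independent on $\{y=0\}$, except with probability $j/|\F|$. Conversely, every flag that is independent on $\{y=0\}$ satisfies $sp(u)\cap B_0=0$. These flags are exactly
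\[
u=C^{-1}\big(y'-G(y)\big),
\]
where $C$ is an invertible $j\times j$ matrix and $G$ is a $j$-tuple of linear forms. Define polynomials $f_\alpha$ by
\[
f(z+Cw,\,y)=\sum_\alpha f_\alpha(C,y,z)\,w^\alpha .
\]
Interpolation in $w$ gives black boxes for them, and $f=\sum_\alpha f_\alpha(C,y,G(y))u^\alpha$.

Put $y=(1,\bar y)$, so that linear forms in $y$ correspond to polynomials of degree at most $1$ in $\bar y$. For each $\alpha$ with $|\alpha|\le d$, we form a system in the variables $\bar y$, with parameters $C$ and unknowns $z_1,\dots,z_j$ of degree bound $1$. It consists of
\begin{itemize}
\item the equations $f_\beta(C,y^1,z^1)$, for all $\beta$ lexicographically less than $\alpha$ with $|\beta|\le d$;
\item if $|\alpha|<d$, the equations of Lemma \ref{lem:split} for $g(\xi)=f_\alpha\big(C,\sum_{l=1}^3\xi_ly^l,\sum_{l=1}^3\xi_lz^l\big)$;
\item the inequation $\det(C)\,f_\alpha(C,y,z)$.
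\end{itemize}
The first and third items say that $u$ is a flag with $\ord_u(f)=\alpha$ and $\ini_u(f)=P$, where $P(y)=f_\alpha(C,y,G(y))$. After the substitution $z^l=G(y^l)$, the form $g$ is the restriction of $P$ to a generic three dimensional subspace, and $g_0=P(y^3)\neq0$. By Lemmas \ref{lem:split} and \ref{lem:bertini}, the second item then says that $P$ splits.

Each system has polynomially many equations, of polynomial degree. Proposition \ref{prop:solve} with $\E=\F$ therefore finds a flag if there is one, and $P$ is the required black box. \qed

\subsection{Gluing projections: Proof of Lemma \ref{lem:glue}}
A factor $\ell$ of $T$ lies outside $U_1+U_2$ or outside $U_3+U_4$. If $\ell\notin U_a+U_b$ with $a\ne b$, then
\[
sp\{\ell\}=(U_a+sp\{\ell\})\cap(U_b+sp\{\ell\}).
\]
The two spaces on the right correspond to points in the supports of $\pi_{U_a}\mu_T$ and $\pi_{U_b}\mu_T$. By intersecting all such pairs for $(a,b)=(1,2)$ and $(3,4)$, we obtain a set $\mathcal C$ of at most $2d^2$ points that contains the support of $\mu_T$.

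Now solve the linear equations $\pi_{U_j}\mu=\pi_{U_j}\mu_T$, $j\in[4L]$, for $\mu\in\Q^{\mathcal C}$. We claim that $\mu_T$ is the only solution. Otherwise some nonzero $\mu'\in\Q^{\mathcal C}$ has all $4L$ projections equal to zero. A point $\ell$ in its support lies outside $U_1+\dots+U_{2L}$ or outside $U_{2L+1}+\dots+U_{4L}$. Call that sum $U$. Lemma \ref{lem:cube}, applied on $\ell+U$, gives $|\mathcal C|\ge2^{2L}\ge4d^2$, a contradiction. \qed

\section{Proof of Proposition \ref{prop:sep}}

Let $T_1,\dots,T_m$ be the gates, and let $A=\K[\hat T_1,\dots,\hat T_m]\subset\K[t_0,t]$.

\begin{lemma}
The polynomial $h$ is not integral over $A$.
\end{lemma}
\begin{proof}
We first show that setting $t_0=0$ is injective on $A$. Suppose that $P(\hat T_1,\dots,\hat T_m)$ vanishes at $t_0=0$, that is, $P(T_1(Vt),\dots,T_m(Vt))=0$. Write $P=\sum_j\kappa_jP_j$, where the $P_j$ have coefficients in $\Fb$ and the $\kappa_j\in\K$ are linearly independent over $\Fb$. The $T_i(Vt)$ have coefficients in $\Fb$, so $P_j(T_1(Vt),\dots,T_m(Vt))=0$ for every $j$. Faithfulness gives $P_j(T_1,\dots,T_m)=0$. Hence $P(\hat T_1,\dots,\hat T_m)=0$.

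Now suppose that $h^e+a_1h^{e-1}+\dots+a_e=0$ with $a_i\in A$ and $e$ minimal. Since $h\ne0$, minimality gives $a_e\ne0$. But $t_0$ divides $h$, so $a_e$ vanishes at $t_0=0$. This contradicts injectivity.
\end{proof}

By Lemma \ref{lem:val}, the field $\K(t_0,t)$ has a valuation $\nu$ with $\nu(\hat T_i)\ge0$ for all $i$ and $\nu(h)<0$. Since $\K\subset A$, the valuation is zero on $\K\setminus\{0\}$.

\paragraph{Choosing the factors:} For each $e\in[\delta]$, list the forms $\hat g$, where $g$ is a factor of degree $e$, in non-increasing order of $\nu(\hat g)$. Keep those that are not in the $\K$-span of their predecessors. At most $\binom{r+e}{e}$ are kept. Let $\hat g_1,\dots,\hat g_N$ be all the kept forms, so that $N\le\sum_{e=1}^\delta\binom{r+e}e<\binom{r+\delta+1}\delta$. By construction, for every factor $g$, the form $\hat g$ is a $\K$-linear combination of kept forms of the same degree and of value at least $\nu(\hat g)$.

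Write $\hat g^\alpha=\prod_j\hat g_j^{\alpha_j}$. Divide the vectors $\alpha\in\mathbb N^N$ with $\sum\alpha_j\deg g_j=d$ into two sets: $\mathcal A^+$, where $\nu(\hat g^\alpha)\ge0$, and $\mathcal A^-$, where $\nu(\hat g^\alpha)<0$. Expanding every factor of a gate writes $\hat T_i$ as a combination of products $\hat g^\alpha$ of value at least $\nu(\hat T_i)\ge0$. So $\hat f$ lies in the $\K$-span of $\{\hat g^\alpha:\alpha\in\mathcal A^+\}$. Every element of this span has nonnegative value, so $h$ is not in it.

\paragraph{Choosing the weights:} It remains to find small integers $\omega$ with
\[
\alpha\cdot\omega\ge0\quad(\alpha\in\mathcal A^+),\qquad\alpha\cdot\omega\le-1\quad(\alpha\in\mathcal A^-).
\]
Suppose there were no rational solution. By Farkas' lemma there would be nonnegative integers $y_\alpha$, not all zero on $\mathcal A^-$, with $\sum_{\mathcal A^+}y_\alpha\alpha=\sum_{\mathcal A^-}y_\alpha\alpha$. If $\beta$ denotes this common vector, then $\nu(\hat g^\beta)$ would be both nonnegative and negative.

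So the polyhedron is nonempty. Cramer's rule, applied to a minimal face, gives a point in it whose coordinates have a common positive integer denominator and integer numerators of absolute value at most $N!\,d^N$. Multiplying by the denominator preserves the inequalities. \qed

\section{Proof of Proposition \ref{prop:solve}}

The algorithm is recursive. For each system we keep a bound $D$ on its degree in the slot variables, and a bound $D'\ge D$ on its degree in the parameters. We may assume that $|\F|$ is larger than all the degrees that occur, since otherwise the claimed error bound is vacuous.

\subsection{The children of a system}\label{sec:children}
Let $c\ge1$ and fix points $a^1,a^2,a^3\in\F^n$. A \emph{child} of the system is specified by an equation $\Phi\in\{\Phi_1,\dots,\Phi_s\}$, a slot $l\in[3]$, a vector $\alpha\in\{0,\dots,D\}^c$, a power $q$ of $p$ with $1\le q\le D$, and an index $i\in[c]$. Put $a=a^l$ and $e=e_i$.

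In $\Phi$, rename slot $l$ as $(x,z)$. In the other two slots, set $x^{l'}=a^{l'}$ and regard the $z^{l'}$ as $2c$ new parameters $\theta^\circ$. Call the result $\Phi^\circ(\theta,\theta^\circ,x,z)$. Take $c$ further parameters $\zeta$, write $\vartheta=(\theta,\theta^\circ,\zeta)$, and expand
\[
(\partial_z^{(\alpha)}\Phi^\circ)(\theta,\theta^\circ,a+y,\zeta+w)=\sum_{\beta,\gamma}C_{\beta,\gamma}(\vartheta)\,y^\beta w^\gamma .
\]
Let $\tilde C_{\beta,\gamma}$ be obtained from $C_{\beta,\gamma}$ by taking the $q$-th root of every coefficient. Then $\tilde C_{\beta,\gamma}(\vartheta)^q=C_{\beta,\gamma}(\vartheta^q)$, where powers of tuples are taken coordinatewise. Define
\[
\Theta(\vartheta,y,w)=\sum_{|\beta|+|\gamma|\le\delta}\tilde C_{q\beta,q\gamma}(\vartheta)\,y^\beta w^\gamma ,
\]
and let $A_j(\vartheta)$ be the coefficient of the monomial $w_j$ in $\Theta$.

The parameters of the child are $\vartheta$ and one more, $\eta$. Its unknowns are
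\[
w_{j,t}\qquad\text{for } j\in[c],\ \ 1\le t\le\min(e,e_j),\ \ (j,t)\ne(i,e).
\]
The degree bound of $w_{j,t}$ is $t$ if $t<e$, and $e_j$ if $t=e$.

Give weight $1$ to the variables $y$ and weight $t$ to $w_{j,t}$. Substitute $w_j\mapsto\sum_{t<e}w_{j,t}$ in $\Theta$ for all $j$, and let $R(\vartheta,y,w)$ be the part of weight $e$ of the result. We use the omitted symbol $w_{i,e}$ as an abbreviation:
\begin{equation}\label{eq:elim}
w_{i,e}:=-\eta\Big(R(\vartheta,x-a,w)+\sum_{j\ne i,\ e_j=e}A_j(\vartheta)\,w_{j,e}\Big).
\end{equation}
The equations and the inequation of the child are obtained from those of the parent by making, in every slot, the substitution
\begin{equation}\label{eq:subst}
\theta\mapsto\theta^q,\qquad z_j\mapsto\zeta_j^q+\sum_{t=1}^{\min(e,e_j)}w_{j,t}\quad(j\in[c]).
\end{equation}

\begin{lemma}\label{lem:sound}
The formulas \eqref{eq:subst} map solutions of a child to solutions of the parent.
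\end{lemma}
\begin{proof}
The equations and the inequation hold by construction. If the unknowns of the child respect their degree bounds, then \eqref{eq:elim} has degree at most $e$ in $x$. So the image of $z_j$ has degree at most $e_j$ for every $j$.
\end{proof}

\subsection{Analysis of Algorithm \ref{alg:solve}}

\begin{algorithm}[H]
\caption{Candidate solutions of a system}\label{alg:solve}
\textbf{Input -} Black-box access to a system, bounds $D,D'$.\\
\textbf{Output -} A list of candidate solutions.
\begin{enumerate}
\item In each $\Phi_j$, specialize the slot variables at $(D'+1)^b$ random points, and interpolate the resulting polynomials in $\theta$. Pick a random point $(x^\circ,z^\circ)$. Use Lemma \ref{lem:eqs}, with one extra variable for an inverse, to look for a common zero $\theta\in\E^b$ of these polynomials with $\Psi(\theta,x^\circ,z^\circ)\ne0$. If one is found, list it together with the constant tuple $G=z^\circ$.
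\item If $c\ge1$, pick random $a^1,a^2,a^3$. Run the algorithm on every child, and list the images of its candidates under \eqref{eq:subst}.
\item {\bf Return} the list.
\end{enumerate}
\end{algorithm}

Fix a solution $(\theta^*,G)$ over $\E$. There are two cases.

\begin{lemma}\label{lem:leaf}
Suppose that every $\Phi_j(\theta^*,\cdot)$ is the zero polynomial in the slot variables. Then Step 1 lists a solution, except with probability $O(sD(D'+1)^b)/|\F|$.
\end{lemma}
\begin{proof}
The coefficients of $\Phi_j$ with respect to the slot variables span a subspace of $\F[\theta]$ of dimension at most $(D'+1)^b$. Every specialization lies in this subspace. As long as the specializations so far span a proper part of it, the next one enlarges their span, except with probability $D/|\F|$. So with high probability they span all of it, for every $j$. Their common zeros are then exactly the $\theta$ for which all $\Phi_j(\theta,\cdot)$ are zero, and anything listed in Step 1 is a solution.

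Moreover, $\Psi(\theta^*,x,z)$ is a nonzero polynomial. So $\Psi(\theta^*,x^\circ,z^\circ)\neq0$ except with probability $D/|\F|$, and then $\theta^*$ shows that the required zero exists.
\end{proof}

If $c=0$, the hypothesis of Lemma \ref{lem:leaf} always holds.

\begin{lemma}\label{lem:child}
Suppose that $\Phi(\theta^*,\cdot)\ne0$ for some equation $\Phi$. Then some child has a solution over $\E$, except with probability $2\delta D/|\F|$.
\end{lemma}
\begin{proof}
\emph{Choice of $l$.} Substitute $z^1=G(x^1)$, $z^2=G(x^2)$, $z^3=G(x^3)$ into $\Phi(\theta^*,\cdot)$, one after another. Let $l$ be the first step that gives zero. The polynomial just before this step is nonzero and has degree at most $\delta D$. Except with probability $\delta D/|\F|$, it stays nonzero when we set $x^{l'}=a^{l'}$ for $l'\ne l$. We can then give the $z^{l'}$ with $l'>l$ values in $\F$ that keep it nonzero. Let $\theta^{\circ*}$ consist of these values and of the $G(a^{l'})$ for $l'<l$. Then
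\[
F(x,z)=\Phi^\circ(\theta^*,\theta^{\circ*},x,z)\quad\text{satisfies}\quad F\ne0,\quad F(x,G(x))=0 .
\]

\emph{Choice of $\alpha$ and $q$.} Among the $\alpha$ for which $\partial_z^{(\alpha)}F$ is nonzero and vanishes at $z=G(x)$, choose one with $|\alpha|$ largest. Such $\alpha$ exist, since $\alpha=0$ qualifies. Put $F'=\partial_z^{(\alpha)}F$. It must involve $z$, so there is a largest power $q$ of $p$ with $F'\in\E[x,z_1^q,\dots,z_c^q]$, and $q\le D$.

Some $z_j$ occurs in $F'$ with an exponent $qm$ where $p\nmid m$. Since $\binom{qm}{q}\equiv m\pmod p$, we have $\partial_{z_j}^{(q)}F'\ne0$. This polynomial is a scalar multiple of a Hasse derivative of $F$ of order $|\alpha|+q$. By maximality it does not vanish at $z=G(x)$. None of these choices depends on $a=a^l$. So, except with probability $\delta D/|\F|$,
\begin{equation}\label{eq:smooth}
(\partial_{z_j}^{(q)}F')(a,G(a))\ne0\quad\text{for some }j .
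\end{equation}

\emph{Taking a $q$-th root.} Since $\E$ is perfect, there is a tuple $\vartheta^*$ over $\E$ whose $q$-th power is $(\theta^*,\theta^{\circ*},G(a))$. Put $H(y)=G(a+y)-G(a)$, so that $H(0)=0$. The polynomial $F'(a+y,G(a)+w)$ lies in $\E[y,w_1^q,\dots,w_c^q]$ and vanishes at $w=H(y)$. Therefore
\[
\sum_{\beta,\gamma}\tilde C_{\beta,q\gamma}(\vartheta^*)^q\,y^\beta H(y)^{q\gamma}=0 .
\]
Keep only the monomials in $y$ all of whose exponents are divisible by $q$. Each $H^{q\gamma}$ consists of such monomials, so this keeps exactly the terms in which $q$ divides $\beta$. Taking the $q$-th root gives
\[
\sum_{\beta,\gamma}\tilde C_{q\beta,q\gamma}(\vartheta^*)\,y^\beta H(y)^\gamma=0 .
\]
As $H(0)=0$, the terms with $|\beta|+|\gamma|>\delta$ contribute only in degrees above $\delta$. Hence
\begin{equation}\label{eq:jet}
\Theta(\vartheta^*,y,H(y))\ \text{ has no terms of degree at most }\delta .
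\end{equation}

\emph{Choice of $i$.} The left side of \eqref{eq:smooth} equals $A_j(\vartheta^*)^q$, so some $A_j(\vartheta^*)$ is nonzero. Among these indices choose $i$ with $e=e_i$ largest. For $t<e$ let $H_{j,t}$ be the homogeneous part of $H_j$ of degree $t$. Let $H_{j,e}$ be the sum of its parts of degree at least $e$.

Consider the terms of degree $e$ in \eqref{eq:jet}. The monomial $w_j$ of $\Theta$ contributes nothing if $e_j<e$. It also contributes nothing if $e_j>e$, because then $A_j(\vartheta^*)=0$. If $e_j=e$, it contributes $A_j(\vartheta^*)H_{j,e}$. Every other monomial of $\Theta$ is either free of $w$ or has degree at least two, so its contribution involves only the $H_{j,t}$ with $t<e$. Together these other monomials contribute $R$. Thus
\[
\sum_{j:\,e_j=e}A_j(\vartheta^*)H_{j,e}+R\big(\vartheta^*,y,(H_{j,t})_{t<e}\big)=0 .
\]
Now set $\vartheta=\vartheta^*$, $\eta=1/A_i(\vartheta^*)$ and $w_{j,t}=H_{j,t}(x-a)$ for $(j,t)\ne(i,e)$. These polynomials respect the degree bounds of the child. By the last identity, \eqref{eq:elim} evaluates to $H_{i,e}(x-a)$. So \eqref{eq:subst} evaluates to $(\theta^*,G)$, and we have found a solution of the child.
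\end{proof}

\begin{lemma}\label{lem:time}
The recursion depth of Algorithm \ref{alg:solve} is bounded in terms of $c$ and $\delta$. Its running time is $(nsD\log|\F|)^{C}$, with $C$ as in Proposition \ref{prop:solve}.
\end{lemma}
\begin{proof}
Let $c_t$ be the number of unknowns with degree bound $t$. Passing to a child leaves $c_t$ unchanged for $t>e$ and lowers $c_e$ by one. So the vector $(c_\delta,\dots,c_1)$ decreases lexicographically. The new vector depends only on the old one and on $e\in[\delta]$. The possible sequences of vectors thus form a finitely branching tree with no infinite path. By K\H{o}nig's lemma this tree is finite, which bounds the depth in terms of $c$ and $\delta$.

A child has at most $\delta c$ unknowns and $b+3c+1$ parameters. The right sides of \eqref{eq:subst} have degree at most $\delta$ in the slot variables and at most $D'+D+1$ in the parameters. So for the child we may take the bounds $\delta D$ and $4\delta DD'$. Hence every system in the recursion has boundedly many unknowns and parameters, and degree polynomial in the original $D$. It has at most $3sc(D+1)^{c+1}$ children, in terms of its own $c$ and $D$.

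A monomial $y^{q\beta}$ with $|\beta|\le\delta$ involves at most $\delta$ variables. So $\Theta$ can be computed explicitly, by interpolating $\Phi^\circ$ in at most $b+3c+\delta$ variables for each of $n^{O(\delta)}$ sets of coordinates. A query to a child costs one query to its parent and an evaluation of \eqref{eq:subst}. Step 1 takes polynomial time by Lemma \ref{lem:eqs}. All the systems are defined over $\F$, and each candidate lies in the single extension in which Step 1 found it.

If $\delta=1$, each child has one unknown fewer than its parent. The depth is then at most $c$, there are $b+O(c^2)$ parameters, and all degrees are $(4D)^{O(c+1)}$. By Part 1 of Lemma \ref{lem:eqs}, the exponent for $\E=\Fb$ is polynomial in $b+c$.
\end{proof}

Suppose that the system has a solution. Apply Lemma \ref{lem:child} along a path of the recursion until Lemma \ref{lem:leaf} applies. By Lemma \ref{lem:sound}, the final list then contains a solution, except with probability $(sD)^{O(1)}/|\F|$.

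Finally, we test every candidate at random points $x^1,x^2,x^3\in\F^n$. For a candidate over an extension, we do this by interpolating the $\Phi_j$ and $\Psi$ in their remaining variables, of which there are at most $b+3c$. Each test errs with probability at most $\delta D/|\F|$. We output a candidate that passes, or $\#$ if none does. This proves Proposition \ref{prop:solve}. \qed

\end{document}
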